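# Smooth models for transformations of slow entropy growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ergodic transformation is isomorphic to a $C^\infty$ volume-preserving diffeomorphism of a closed manifold whenever it has a generator whose names of length $N$ have entropy $O(N^\gamma)$ for some $\gamma<1/2$. If this entropy is $N^{o(1)}$, the manifold can be $\mathbb T^3$. This covers all ergodic systems with discrete spectrum, all ergodic interval exchanges, primitive substitutions, and the time-one map of the modular horocycle flow. Every odometer also has a smooth model on $\mathbb T^2$.

## 1. Introduction

Throughout, $T$ is an ergodic invertible measure-preserving transformation of a nonatomic standard probability space $(X,\mu)$. A *smooth model* of $T$ is an isomorphic $C^\infty$ diffeomorphism of a compact manifold, equipped with a smooth positive invariant probability density. The smooth realization problem, which goes back to von Neumann, asks which $T$ have one. It motivates the paper of Gerber and Kunde [GK], who note the scarcity of general results.

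**Previous results.** Finite entropy is necessary, by Kushnirenko's theorem. It is sufficient if one allows homeomorphisms or singular measures [LT]. It is not sufficient for smooth models: a recent preprint [O1] constructs a zero-entropy transformation with none.

On the positive side, every compact connected manifold of dimension at least two carries a Bernoulli diffeomorphism [BFK]. In zero entropy, the Anosov–Katok method [AK] realizes Liouville rotations on manifolds with a circle action [FSW], a Gaussian–Kronecker system [Bh], and uniform circular systems with rapidly growing parameters [FW1]. Other constructions realize a prescribed property, such as a loosely Bernoulli square [GK] or simple Lebesgue spectrum [O2].

Many of the simplest systems were not covered. It was a well-known open problem whether an ergodic smooth system can even have an odometer as a factor [FW2; Fo, §7.1.6]. Fayad and Katok [FK, §7] asked for smooth models of an odometer, of generic interval exchanges, and of the time-one map of the horocycle flow on the modular surface.

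**New results.** For a finite partition, or a finite-valued function, $P$, let $H_N(P)$ be the Shannon entropy of $(P,P\circ T,\dots,P\circ T^{N-1})$. For $\gamma\ge0$, call $P$ *$\gamma$-slow* if $H_N(P)\le N^{\gamma+o(1)}$. Call $T$ *$\gamma$-slow* if its $\gamma$-slow partitions generate the $\sigma$-algebra. Translates and finite joins of $\gamma$-slow partitions are $\gamma$-slow, so one $\gamma$-slow generator suffices.

**Theorem A.** *For every $d\ge3$, every $0$-slow transformation is isomorphic to a $C^\infty$ diffeomorphism of $\mathbb T^d$ preserving Lebesgue measure.*

**Theorem B.** *There is a closed $9$-manifold on which every $\gamma$-slow transformation with $\gamma<1/2$ has a smooth model.*

**Theorem C.** *Every odometer has a smooth model on $\mathbb T^2$.*

By [O1], Theorem B needs some restriction beyond zero entropy. I do not know whether the exponent $1/2$ is optimal.

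**Corollary.** *The following systems, when ergodic and nonatomic, have smooth models on $\mathbb T^3$:*

1. *transformations with discrete spectrum;*
2. *interval exchange transformations;*
3. *subshifts with at most $\exp(N^{o(1)})$ words of length $N$, including primitive substitutions and Chacon's transformation;*
4. *unipotent translations of finite-volume homogeneous spaces, compact or not;*
5. *joinings of countably many of these.*

*Proof.* The partitions defined by arcs of values of eigenfunctions in (1), and by intervals in (2), have $O(N)$ names of length $N$. Cases (3) and (5) follow from the definition.

In (4), the maps $T^i$ with $|i|\le N$ are $N^{O(1)}$-Lipschitz. Let $A$ be a small coordinate ball. Outside a set of measure $O(1/N)$, an orbit segment of length $N$ stays at distance at least $N^{-2}$ from $\partial A$. Its name for $\{A,A^c\}$ is then determined by its first entrance time to $A$ and its entrance point to accuracy $N^{-C}$. Hence $H_N(\{A,A^c\})=O(\log N)$. ∎

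**Method.** Approximation by conjugation normally requires very fast periodic approximation, because each perturbation is measured through all earlier conjugacies. Two devices remove this requirement.

First, the $n$-th perturbation is confined to two slow regions, called gates, on which all earlier conjugacies are the identity (§2). Second, any permutation of $2^K$ cubes can be performed at a cost polynomial in $K$ (§3). The permutation is stored in shears of high frequency and tiny amplitude, which hyperbolic maps amplify. The entropy hypothesis bounds the number of cubes needed (§4).

Several ingredients have precedents. The base flow is of Kochergin type [Ko]. Cutting and stacking was realized on noncompact surfaces in [AOW]. Amplification by conjugation underlies the distortion results of [CF, Av]. The use of the baker's map as a computing tape comes from [Mo].

**Conventions.** Logarithms are to base 2. The index $n$ is always sufficiently large, and constants do not depend on it. *Nearly everywhere* means outside a set of measure $O(n^{-2})$. *Nearly uniform* means within $O(n^{-2})$ of uniform in total variation. We use *nearly all* and *nearly determines* in the same sense.

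We prove Theorems A and B together, using a closed manifold $Y$ of dimension $d-2$.

- In **case A**, $\gamma=0$ and $Y=\mathbb T^{d-2}$.
- In **case B**, $\gamma<1/2$, $d=9$ and $Y=\mathcal S\times\mathcal S\times\mathbb T$, where $\mathcal S$ is the mapping torus of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

Put $Z=(0,1)\times Y$. The natural coordinates $z=(x_1,\dots,x_{d-1})$ identify a full-measure open subset of $Z$ with $(0,1)^{d-1}$.

Let $\mathcal D(K)$ be the set of dyadic cubes of side $2^{-K}$ in $(0,1)^d$. For $q\in\mathcal D(K)$ and $j\in\mathbb Z$, the set $q+(0,j)\subset Z\times\mathbb R$ is a *cell of order $K$*, denoted $(q,j)$.

## 2. Towers with slow ends

**Proposition 1.** *There are a two-torus $\Sigma$ with a smooth area form, a volume-preserving diffeomorphism $F$ of $M=\Sigma\times Y$, integers*
$$p_n\asymp2^{n(n+1)},\qquad \tau_n\asymp2^{-n}p_n,\qquad \ell_n=p_n-\tau_n,$$
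*and open sets $\mathcal T_n\subset M$ with coordinates $(z,t)\in Z\times(0,\ell_n)$ of constant Jacobian, with the following properties. Volume is normalized to have total mass one.*

**(S1)** *$F$ acts by $(z,t)\mapsto(z,t+1)$, and $\operatorname{vol}(\mathcal T_n)=1-O(n^{-2})$.*

**(S2)** *The two **gates** $\{t<\tau_n\}$ and $\{t>\ell_n-\tau_n\}$ of $\mathcal T_n$ are disjoint from every $\mathcal T_k$ with $k<n$. On each gate, the chart $(z,t/\tau_n)$ and its inverse have $r$-th derivatives bounded by $2^{C_rn}$.*

**(S3)** *Each column $\{z\}\times(0,\ell_n)$ of $\mathcal T_n$ either misses $\mathcal T_{n+1}$ or lies in one of its columns. In the second case, the two $t$-coordinates differ by a constant in $p_n\mathbb Z+O(p_{n-1})$.*

**(S4)** *Uniformly in $K$, nearly every point of each level $\{j<t<j+1\}$ of $\mathcal T_n$ has this property: its cell of order $K+n^3$ in either of $\mathcal T_n,\mathcal T_{n+1}$ lies in its cell of order $K$ in the other.*

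*Proof.* **The rotation.** Let $\alpha=[0;4,4^2,4^3,\dots]$, with convergent denominators $Q_n\asymp2^{n(n+1)}$, and put $\theta_n=\|Q_{n-1}\alpha\|$. Then
$$Q_n\alpha\equiv(-1)^n\theta_{n+1}\pmod 1,\qquad Q_n\theta_n=1-O(4^{-n}),\qquad \|i\alpha\|\ge\theta_n\quad(0<i<Q_n).$$

Write $\delta=n^{-2}$ and $[u,v]_n=(-1)^n\theta_n[u,v]\subset\mathbb T$. Let $\chi_n$ be the indicator of $[-2\delta,1-2\delta]_n$ convolved with a standard mollifier supported in $(-\delta\theta_n,\delta\theta_n)$. It equals $1$ on $I_n=[-\delta,1-3\delta]_n$. Let $J_n$ be the interior of $[\delta,1-4\delta]_n$.

The sets $J_n\cup(J_n+Q_n\alpha)$ and $\operatorname{supp}\chi_{n+1}$ are disjoint subsets of $I_n$. Moreover,
$$s+i\alpha\notin\operatorname{supp}\chi_n\qquad(s\in I_n,\ 0<i<Q_n),\tag{1}$$
and, uniformly in $k,s,N$,
$$\sum_{0\le i<N}\chi_k(s+i\alpha)=N\theta_k+O(1).\tag{2}$$
To prove (2), write the indicator of an interval of length $\theta_k$ as $\theta_k\pm(\psi(s+Q_{k-1}\alpha)-\psi(s))$, where $\psi$ is a translate of the fractional part. The error is then a difference of two Birkhoff sums of $\psi$ of length $Q_{k-1}$. The Denjoy–Koksma inequality bounds it, and convolution preserves the bound.

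Start at a large index $n_0$, with $p_{n_0-1}=Q_{n_0-1}$. Inductively choose $w_n\in[2^{-n}Q_n,2^{1-n}Q_n]$ so that
$$w_n\in2p_{n-1}\mathbb Z+[0,1),\qquad p_n:=Q_n\Big(1+\sum_{k<n}w_k\theta_k\Big)+w_n\in\mathbb Z.\tag{3}$$
This is possible because $p_{n-1}\asymp4^{-n}Q_n$. Put $\tau_n=\lfloor w_n/24\rfloor$.

**The flow.** Choose even smooth functions $0\le\beta_n\le1$, equal to $1$ for $|a|\le\frac18+\frac1{n+1}$, supported in $|a|<\frac18+\frac1n$, with $\|\beta_n\|_{C^r}\le C_rn^{2r}$. For $|a|\le\frac12$, set
$$\lambda_n=\frac{w_n}{\int\beta_n},\qquad \rho(a,s)=1+\sum_n\lambda_n\beta_n(a)\chi_n(s),\qquad B(a,s)=\int_0^s\rho(a,v)\,dv.$$
Since $\lambda_n\theta_n\asymp2^{-n}$, the function $B$ is continuous, and it is smooth off $E=\{|a|\le\frac18,\ s\in\mathbb Z\}$. The function $B(a,1)$ is smooth. Define $s=s(a,b)$ by $b=B(a,s)$.

We claim that $s(a,b)$ is smooth everywhere. The sets $U_n=\operatorname{supp}\beta_n\times\operatorname{supp}\chi_n$ are neighborhoods decreasing to $E$. On $U_n\setminus U_{n+1}$, regard $B$ as a function of $(a,s/\theta_n)$. Its derivatives of each fixed order are polynomially bounded in $n$. Its derivative in the second variable is at least $\lambda_{n-1}\theta_n\ge2^{-4n}$. By implicit differentiation, the $r$-th derivatives of $s(a,b)$ there are at most $\theta_n2^{C_rn}$, which tends to $0$. Thus $s(a,b)$ is smooth, and flat on the image of $E$.

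Form $\Sigma$ from the strip $|a|\le\frac12$ by the identifications
$$(a,b)\sim(a,b+B(a,1)),\qquad(\tfrac12,b)\sim(-\tfrac12,b+\alpha).$$
It is a torus with area form $da\,db$ and area $1+\sum w_k\theta_k$. The vector field $s_b\partial_a-s_a\partial_b$ is smooth and area-preserving. In coordinates $(a,s)$ it is $\rho^{-1}\partial_a$. Let $F$ be the product of its time-one map with the identity of $Y$.

Away from orbits that run into $E$, the return map to $\{a=0\}$ is $s\mapsto s+\alpha$. The return time is $\frac12(R(s)+R(s+\alpha))$, where $R=1+\sum w_k\chi_k$.

Suppose $s+jQ_n\alpha\in I_n$ for $0\le j\le i$. By (1)–(3), the terms $1+\sum_{k\le n}w_k\chi_k$ contribute
$$ip_n+O(p_{n-1})\tag{4}$$
to the time of the first $iQ_n$ returns, uniformly in $i$.

**The towers.** For $s\in J_n$, the terms with $k>n$ contribute nothing to the first $Q_n$ returns. These returns therefore take time $r_n(s)=p_n+O(p_{n-1})>\ell_n$. The intervals $J_n+i\alpha$, $0\le i<Q_n$, are disjoint. So flowing $\{0\}\times J_n$ for $0<t<\ell_n$ gives an embedded flow box, with area form $ds\,dt$. Let $\mathcal T_n$ be its product with $Y$, and let $x_1$ parametrize $J_n$ affinely. Computing $|J_n|\ell_n$ gives (S1).

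The gates lie in the region where $|a|\le\frac18$ and $s\in J_n\cup(J_n+Q_n\alpha)$. For $k<n$, this interval is contained in $\operatorname{supp}\chi_{k+1}$, which $\mathcal T_k$ avoids by (1).

In this region $\rho$ is a constant $c_n\asymp w_n$, and $b$ is affine in $x_1$ with slope of size $\asymp2^{-n}$. On the two gates respectively,
$$a=t/c_n,\qquad a=(t-r_n(s))/c_n.$$
For $k<n$, only $O(Q_n\theta_k)$ of the terms $w_k\chi_k(s+i\alpha)$ in $r_n(s)$ are nonzero. Hence $|\partial_{x_1}^rr_n|\le C_rn^{2r}Q_n$. This proves (S2).

A flow line can enter or leave $\mathcal T_{n+1}$ only through its gates, which gives the first assertion of (S3). Suppose the column over $s\in J_n$ lies in the column over $s'\in J_{n+1}$. Then $s=s'+m\alpha$ with $0<m<Q_{n+1}$. For $i=\lfloor|s-s'|/\theta_{n+1}\rfloor$, we have
$$0\le iQ_n<Q_{n+1},\qquad\|(m-iQ_n)\alpha\|<\theta_{n+1}.$$
Thus $m=iQ_n$. The points $s'+jQ_n\alpha$, $0\le j\le i$, lie between $s'$ and $s$, so (4) applies. The term $k=n+1$ adds $w_{n+1}/2$ to the travel time, and later terms add nothing. Now (3) gives (S3).

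Finally, the travel time is a sum of $O(Q_{n+1})$ terms, each with derivative $2^{O(n^2)}$. So the change of tower coordinates and its inverse have first derivatives $2^{O(n^2)}$. Property (S4) therefore holds at every point of the overlap which, in both towers, has distance at least $n^{-2}2^{-K}$ from the boundary of its cell of order $K$. This condition holds nearly everywhere and is invariant under $t\mapsto t+1$. ∎

## 3. Permuting cells inside the gates

A *dyadic map of order $K$* is a bijection of $Z\times\mathbb R$, modulo null sets, that commutes with $t\mapsto t+1$ and translates each cell of order $K$ onto another. Write $[h,F]=hFh^{-1}F^{-1}$.

**Proposition 2.** *Let $g_n$ be dyadic maps of orders $K_n\le p_n^{\gamma+o(1)}$ that change $t$ by $O(p_{n-1})$. There are volume-preserving diffeomorphisms $h_n$ of $M$, supported in $\mathcal T_n$, such that:*

1. *$h_n=g_n$ nearly everywhere on $\mathcal T_n$;*
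2. *$[h_n,F]$ is supported in the gates of $\mathcal T_n$;*
3. *$\sum_nd_{C^r}([h_n,F],\mathrm{id})<\infty$ for every $r$.*

In this section we omit the subscript $n$. We may assume $K\ge n^3$. Put $u=t\bmod1$. Digits are binary digits. Exceptional sets for maps commuting with $t\mapsto t+1$ are measured in $Z\times\mathbb T$. All our maps preserve measure, so errors add under composition.

Let $\chi$ be a compactly supported cutoff on $(0,1)$, equal to $1$ on $[n^{-2},1-n^{-2}]$, with $\|\chi\|_{C^r}\le C_rn^{2r}$.

A map is *horizontal* if it preserves $t$; its action on $z$ may depend on $u$. Call a sequence of horizontal maps *cheap* if its terms agree nearly everywhere with the endpoints of isotopies $I_{v,u}$, $0\le v\le1$, of the following kind. The isotopy starts at the identity and is generated by compactly supported divergence-free fields $V_{v,u}$ on $Z$, with
$$\|V\|_r\le C_r\tau^{1-\varepsilon}\quad\text{for all }r.\tag{5}$$
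Here $\varepsilon>0$ is independent of $r$ and $n$, and $\|\cdot\|_r$ is the $C^r$ norm formed with the derivatives $\partial_v,\partial_z,\tau\partial_u$. By concatenation, a product of boundedly many cheap maps is cheap.

**Lemma 3.** *Horizontal dyadic maps of order $O(K)$ are cheap.*

### Proof of Lemma 3

Enlarging $K$ by a constant factor, assume the order is $K$. We use two kinds of elementary maps.

**Switches.** A *switch* flips one digit of $z$ exactly when a given Boolean function $\Phi$ of the other digits of $z$ and $u$ equals $1$.

Every permutation $\pi$ of $\{0,1\}^k$ is a product of $2k-1$ permutations, each changing only one coordinate, in the order $1,\dots,k,\dots,1$ [Be]. To see this, join the last $k-1$ digits of each word $w$ to those of $\pi w$. The resulting bipartite multigraph is $2$-regular, so it splits into two perfect matchings. Use the first digit to record the matching, apply induction to each matching, and then correct the first digit.

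Applying this for each value of the first $K$ digits of $u$, we write a horizontal dyadic map of order $K$ as a product of $O(K)$ switches of order $K$.

**Quarter-turns.** Fix a rectangle in a coordinate plane $(x_i,x_j)$. Its *quarter-turns* are the affine conjugates of the rotations of a square by $\pm\pi/2$. They act as the identity outside the rectangle and on the other coordinates.

A quarter-turn agrees, outside measure $O(\delta)$, with the time-one map of a compactly supported divergence-free field of $C^r$ norm at most $C_r\delta^{-C_r}$. Indeed, on $[-1,1]^2$ put $P=(1-x^2)(1-y^2)$. The area of $\{P\ge c\}$ is
$$A(c)=4(1-c)\int_0^1\sqrt{\frac{1-v^2}{1-(1-c)v^2}}\,dv.$$
This is smooth on $(0,1]$, and its derivatives are bounded by powers of $1/c$. The Hamiltonian flow of $A\circ P$ has period one on every level curve. Rotation by $\pi/2$ commutes with this flow and has order four on each curve, so it is the time $\pm\frac14$ map. Now cut off the Hamiltonian, as a function of $P$, where $P<\delta^2$. Also cut it off within $\delta$ of the endpoints of the other coordinates.

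**Case A.** In any coordinate plane, the baker's map is a quarter-turn of the unit square followed by the opposite quarter-turns of its lower and upper halves. It shifts the two-sided sequence formed by the digits of the two coordinates.

Two adjacent squares of side $\frac12$ are exchanged by a half-turn of their union followed by a half-turn of each. Thus quarter-turns give every invertible operation on the two leading digits. Conjugating by powers of the baker's map gives every such operation on two neighboring digits.

Put $m=K^2$. It follows that each of the following is a product of $K^{O(1)}$ quarter-turns from a fixed finite list:

- any rearrangement of the first $m+1$ digits of all the coordinates;
- the map $C$ that adds digit $m$ of $x_2$ to digit $m+1$, modulo $2$.

Given a switch, rearrange the digits so that its target is digit $m+1$ of $x_2$ and its controls in $z$ are among the first $dK$ digits of $x_1$. Define
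$$A:\ x_2\mapsto x_2+2^{-m}\Phi(x_1,u)\pmod1.$$
The switch is exactly $A^{-1}CAC$. The two applications of $C$ add to the target the values of digit $m$ before and after $A$, and these differ by $\Phi$. The final $A^{-1}$ undoes the addition, including all carries.

Our horizontal map is now a product of $\nu=K^{O(1)}$ quarter-turns and maps $A^{\pm1}$. Approximate each with error $O(\delta)$, where $\delta=n^{-2}/\nu$. For $A$, smooth $\Phi$ at scale $\delta2^{-dK}$ to a function $\widetilde\Phi$ vanishing near $x_1=0,1$. Then
$$\|2^{-m}\widetilde\Phi\,\partial_{x_2}\|_r\le C_r2^{-K^2}(\tau2^{dK}/\delta)^r\le C_r'.$$
Concatenating the $\nu$ flows gives $\|V\|_r\le C_rK^{C_r}$. Since $K=\tau^{o(1)}$, this proves (5).

**Case B.** Let $x$ and $y$ be the first torus coordinates in the two copies of $\mathcal S$. A *shear* is a dyadic map of order $O(K)$ that adds a function of $(y,u)$ to $x$, or a function of $(x,u)$ to $y$, modulo $1$.

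*Reduction to shears.* Let $b$ be the integer formed by the first $k$ digits of $y$. Let $a$ be the integer formed by the $k$ digits of $x$ ending at position $j$. Perform the following shears, always using the current values of $a$ and $b$:
$$x\mapsto x+2^{-j}b,\qquad y\mapsto y-2^{-k}a,\qquad x\mapsto x-2^{-j}\big((-b)\bmod2^k\big).$$
They replace $(a,b)$ by $(b,-a\bmod2^k)$ and leave all other digits unchanged. Conjugation by a quarter-turn does the same with any coordinate other than $x$ in place of $y$.

Thus boundedly many shears and quarter-turns pack the first $K$ digits of all coordinates of $z$ into $x$. After conjugation by this packing map, our map permutes only digits of $x$, under the control of $u$. It is a product of $O(K)$ switches.

Each switch takes seven shears. Exchange the target with the first digit of $y$, using $k=1$ above. Add $\Phi(x,u)/2$ to $y$, and exchange back. It remains to show that a product of $O(K)$ shears is cheap.

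*Amplification.* Cut $\mathcal S$ along a fiber, obtaining $\mathbb T^2\times(0,1)$ with height coordinate $w$. For an eigenvector $e$ of the monodromy, the field $\chi(w)e$ is smooth and divergence-free on $\mathcal S$. For one choice of sign, the time $\pm nK$ map of the suspension flow pushes it forward to $\lambda^{-nK}\chi(w)e$, where $\lambda>1$ is the expanding eigenvalue.

Write $(1,0)$ as a sum of two eigenvectors, and smooth the step function in each shear with error $n^{-2}/K$. The product of shears then agrees nearly everywhere with the product of the time-one maps of fields
$$U_i=\Phi_i\,\chi(w)e_i,\qquad1\le i<\nu=O(K),\qquad\|U_i\|_r\le2^{C_rK}.$$
Each $U_i$ acts in one copy of $\mathcal S$. Its coefficient $\Phi_i$ depends only on $u$ and the other copy, and includes the height cutoff of that copy. Both heights are preserved, so the error from the height cutoffs is incurred only once.

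We use the circle coordinate $\varphi$ of $Y$ as a clock. Fix a smooth loop $(\kappa_1,\kappa_2):\mathbb T\to\mathbb R^2$ taking the values $(\pm1,0)$ and $(0,\pm1)$ on four arcs. Let $S_1,S_2$ generate the two suspension flows, and let $G$ be the time-one map of
$$nK\big(\kappa_1(\varphi)S_1+\kappa_2(\varphi)S_2\big).$$
Over one of the four arcs, $G_*U_i=\lambda^{-nK}U_i$. Let $b_i$ be a translate of a fixed bump of integral one, supported in the lift of that arc to $(i,i+1)$.

Let $E_v$ be the isotopy generated by
$$W_v=\nu\chi(\varphi)\sum_ib_i(\varphi+\nu v)U_i,\qquad0<\varphi<1.$$
Where $\chi(\varphi)=1$, its endpoint $E_1$ is the required product of time-one maps. Let $R_v$ add $\nu v$ to $\varphi$. The isotopy $GR_vE_vG^{-1}$ runs from the identity to $GE_1G^{-1}$. Its generator is
$$\nu\partial_\varphi+\nu nK\big(\kappa_1'S_1+\kappa_2'S_2\big)+\lambda^{-nK}(R_v)_*W_v.$$
For every $r$, this has norm at most
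$$C_r\big(nK^2+\lambda^{-nK}2^{C_rK}\big)\le C_r'nK^2.$$

Concatenate with the flows defining $G$ and $G^{-1}$ to obtain an isotopy $I_v$ ending at $E_1$. For compact support in $Z$, replace it by $I_{v\chi(x_1)}$. The resulting generator satisfies
$$\|V\|_r\le C_rn^{C_r}K^2\le\tau^{2\gamma+o(1)}.$$
Since $2\gamma<1$, this proves (5). ∎

### Proof of Proposition 2

**Step 1: factorization.** Choose a power of two $c\asymp n^2p_{n-1}$, and put $L(z,t)=(z,t+cx_1)$. We show that $g$ agrees nearly everywhere with a product of boundedly many maps, each of which is $L^{\pm1}$ or horizontal dyadic of order $O(K)$.

First consider a *vertical* dyadic map $(z,t)\mapsto(z,t+\sigma(z))$ of order $O(K)$, with $\sigma=O(p_{n-1})$. After conjugating by a rearrangement of digits, we may assume that $\sigma$ does not depend on $x_1$. Let $\kappa$ add $\sigma/c$ to $x_1$ modulo $1$. Then $\kappa^{-1}L\kappa L^{-1}$ equals the vertical map unless this addition wraps around. That event has measure $O(n^{-2})$.

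For general $g$, let $a$ be the integer formed by the first $K$ digits of $u$, and let $b$ be formed by digits $K+1,\dots,2K$ of $x_1$. Let $A$ be the vertical map adding $2^{-K}b$ to $t$. Let $C$ be the horizontal map replacing $b$ by $a-b\bmod2^K$. Then $W=A^{-1}CA$ exchanges $a$ and $b$ and changes nothing else. Consequently,
$$WgW(z,t)=(\pi(z),t+\sigma(z)),\qquad\sigma=O(p_{n-1}).$$
This is a vertical map followed by a horizontal one, which proves the factorization.

**Step 2: switching the factors on and off.** Let $g^1,\dots,g^m$ be the factors, in order of application. Fix a smooth $\omega:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Put
$$D(t)=m\min(t,\ell-t)/\tau,\qquad\omega_i(t)=\omega(D(t)-i+1).$$
We estimate norms in the coordinates $(z,t/\tau)$.

If $g^i$ is horizontal, take the isotopy from Lemma 3 and set $\phi_i(z,t)=(I_{\omega_i(t),u}(z),t)$. Then
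$$[\phi_i,F](z,t)=\big(I_{\omega_i(t),u}\,I_{\omega_i(t-1),u}^{-1}(z),\,t\big).$$
This follows $V$ for the time $\omega_i(t)-\omega_i(t-1)$, a function whose $C^r$ norm is $O_r(1/\tau)$. By (5), $[\phi_i,F]$ is within $C_r\tau^{-\varepsilon}$ of the identity.

If $g^i=L^{\pm1}$, let $\phi_i$ be the time-one map of
$$\dot t=\partial_{x_1}\mathcal H,\qquad\dot x_1=-\partial_t\mathcal H,\qquad\mathcal H=\pm\tfrac c2\,\omega_i(t)\chi(x_1)x_1^2.$$
Since $c/\tau=O(n^22^{-n})$, this field tends to zero in every $C^r$. Hence $\phi_i^{\pm1}$ have bounded derivatives of each order. The map $F$ is translation by $1/\tau$, so $[\phi_i,F]$ is within $C_r/\tau$ of the identity.

In both cases, $\phi_i$ is the identity where $D\le i-\frac34$. Where $D\ge i-\frac14$, it coincides with a map that commutes with $F$ and equals $g^i$ nearly everywhere. It changes $t$ by $o(\tau)$. So $[\phi_i,F]$ is supported in $\{i-1<D<i\}$.

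We use the identity
$$[\phi\psi,F]=[\psi,F]\,[\phi,F]\quad\text{when }\phi\text{ and }[\psi,F]\text{ have disjoint supports}.\tag{6}$$
For $h=\phi_m\cdots\phi_1$, it shows that $[h,F]$ is the product of the disjointly supported maps $[\phi_i,F]$. This gives assertion 2. Assertion 1 follows because $\tau/\ell=O(2^{-n})$.

Finally, by (S2), the $C^r$ distance of $[h,F]$ from the identity on $M$ is at most $2^{C_rn}\tau^{-\varepsilon}$. This is summable because $\log\tau_n\sim n^2$. ∎

## 4. Coding the transformation

We now put coordinates on $X$ that resemble the cells of $\mathcal T_n$. The auxiliary clocks and random digits must themselves have small entropy.

**Lemma 4.** *Let $T$ be $\gamma$-slow. There is a function $b(N)\le N^{\gamma+o(1)}$ with the following property. For every $L\ge1$, $\epsilon>0$ and finite-valued function $\zeta$, there are $\vartheta,U:X\to\{0,\dots,L-1\}$ such that:*

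1. *$H_N(\vartheta)$ and $H_N(U)$ are at most $\log L+b(N)$ for every $N$;*
2. *outside measure $\epsilon$, we have $\vartheta\circ T\equiv\vartheta+1\pmod L$ and $U\circ T=U$;*
3. *the law of $(\zeta,U)$ is $\epsilon$-close to the product of the law of $\zeta$ and the uniform law.*

*Proof.* We first find, for arbitrarily large $w$, a set $A$ with $0<\mu(A)\le1/w$ and $H_N(1_A)\le b_0(N)$. Here $b_0(N)\le N^{\gamma+o(1)}$ must be independent of $w$.

Suppose some $\gamma$-slow partition $P$ defines a nonperiodic process. By the Morse–Hedlund theorem, more than $w$ names of length $w$ have positive measure. Let $A$ be the cylinder of the least likely one. Then $H_N(1_A)\le H_{2N}(P)$ for $N\ge w$.

Otherwise, the $\gamma$-slow partitions generate finite cyclic factors with unbounded periods $w$. Let $A$ be an atom of such a factor. Then $H_N(1_A)\le\log N$ for $N\ge w$.

In either case, for $N\le w$ we have $H_N(1_A)\le NH_1(1_A)\le\log(eN)$. This gives $b_0$.

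Let $r(x)=\min\{i\ge0:T^{-i}x\in A\}$, and for $D\ge1$ put $U_D=\lfloor r/D\rfloor\bmod L$. The $N$-name of $U_D$ is determined by its initial value, the number $\min(N,D-(r\bmod D))$, and the $N$-name of $1_A$. So assertion 1 holds for every $U_D$, with $b(N)=b_0(N)+\log N$.

We have $r\circ T=r+1$ outside $T^{-1}A$. Thus we can take $\vartheta=U_1$ with $A$ small.

For fixed $D$, the law of $r\bmod DL$ tends to uniform as $\mu(A)\to0$. Taking $D$ large and then $A$ small makes $U=U_D$ as close to uniform as we wish. It also makes $\eta=\mu(U\circ T\ne U)$ as small as we wish. For every $J$,
$$\mu(\zeta=v,\ U=i)=\int1_{\{U=i\}}\,\frac1J\sum_{j<J}1_{\{\zeta=v\}}\circ T^j\,d\mu+O(J\eta).$$
Choosing $J$ first, by the mean ergodic theorem, gives assertion 3. ∎

Say that a sequence of functions *generates* if every measurable set can be approximated by unions of level sets of the $n$-th function, with error tending to zero.

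**Proposition 5.** *Let $T$ be $\gamma$-slow. There are integers $k_n\le p_n^{\gamma+o(1)}$ with $k_{n+1}\ge k_n':=k_n+2n^3$, and functions*
$$\xi_n=(c_n,j_n):X\to\mathcal D(k_n')\times\mathbb Z,$$
*with the following properties.*

**(C1)** *$\xi_n$ is nearly uniform on $\mathcal D(k_n')\times\{0,\dots,p_n-1\}$, and $\xi_n\circ T=(c_n,j_n+1)$ nearly everywhere.*

**(C2)** *The sequence $(\xi_n)$ generates.*

**(C3)** *Nearly everywhere, $\xi_n=\Lambda_n\circ\xi_{n+1}$, for a map of the form*
$$\Lambda_n(c,j)=\big(\Gamma_n(\bar c,i),\ j-ip_n-A_n(\bar c,i)\big),\qquad i=\lfloor j/p_n\rfloor.$$
*Here $\bar c\in\mathcal D(k_{n+1})$ is the cube containing $c$, and $0\le A_n<p_{n-1}$.*

*Proof.* Choose an increasing generating sequence of $\gamma$-slow partitions $P_n$. By repeating terms, arrange that $H_{2p_n}(P_n)\le p_n^{\gamma+o(1)}$.

Take clocks $\vartheta_n$ from Lemma 4, with $L=p_n$ and $\epsilon=p_{n+1}^{-3}$. The *$n$-block* of $x$ is the orbit segment of length $p_n$ starting at $T^{-\vartheta_n(x)}x$. Define
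$$a_n=(\vartheta_n-\vartheta_{n-1})\bmod p_{n-1},\qquad j_n=\vartheta_n-a_n.$$

We construct $k_n$, $c_n$ and auxiliary functions $U_n$ inductively, starting from a constant $U$ and $k=0$. Let $\zeta_n(x)$ be the name of the $n$-block of $x$ with respect to
$$P_n^+=\big(P_n,(\vartheta_i,U_i)_{i<n}\big).$$
Put
$$k_n=\max\big(k_{n-1}',\ \lceil n^2H_1(\zeta_n)\rceil+n\big).$$

Call a value $v$ of $\zeta_n$ *typical* if its probability is at least $2^{-n^2H_1(\zeta_n)}$. By Markov's inequality, the typical values have total probability at least $1-n^{-2}$. Allot to each typical $v$ its own family of $\lfloor2^{dk_n}\mu(\zeta_n=v)\rfloor$ cubes in $\mathcal D(k_n)$. The total measure lost by rounding is at most $2^{-n}$.

Take $U_n$ from Lemma 4, with $\zeta=\zeta_n$, $L=2^{dk_n'+n}$ and $\epsilon=p_{n+1}^{-3}$. For typical $v$, enumerate the $M_v$ cubes of $\mathcal D(k_n')$ inside its allotted cubes. On $\{\zeta_n=v\}$, let $c_n$ be cube number $U_n\bmod M_v$. Elsewhere, let $c_n$ be a fixed cube. Then $c_n$ is nearly uniform, and the cube $\bar c_n\in\mathcal D(k_n)$ containing it nearly determines $\zeta_n$.

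*Growth of $k_n$.* We have $H_1(\zeta_n)\le\log p_n+H_{2p_n}(P_n^+)$. Lemma 4 and subadditivity give
$$k_n\le Cn^3\big(k_{n-1}+p_n^{\gamma+o(1)}\big).$$
Since $C^n(n!)^3=p_n^{o(1)}$, it follows that $k_n\le p_n^{\gamma+o(1)}$.

*(C1).* Consider the $n$-blocks along which $\vartheta_n$ runs through $0,\dots,p_n-1$, the clock $\vartheta_{n-1}$ advances correctly, and $U_n$ is constant. They form a Rokhlin tower of measure $1-O(p_n^{-2})$. On this tower, $\vartheta_n$ is the level, and $(c_n,a_n)$ is constant along columns. Since $0\le a_n<p_{n-1}=O(4^{-n}p_n)$, (C1) follows.

*(C2).* On this tower, $\zeta_n$ determines $a_n$. So $\xi_n$ nearly determines both $\zeta_n$ and $\vartheta_n=j_n+a_n$. Together these determine $P_n$.

*(C3).* By definition, $j_{n+1}=ip_n+\vartheta_n$ with $i=\lfloor j_{n+1}/p_n\rfloor$. Thus
$$j_n=j_{n+1}-ip_n-a_n.$$
Nearly every $x$ lies in both Rokhlin towers and has its $n$-block inside its $(n+1)$-block. The smaller block begins at position $a_{n+1}+ip_n$ of the larger. Hence $\zeta_{n+1}$ and $i$ determine $\zeta_n$, $U_n$ and $a_n$, and therefore $c_n$. Since $\bar c_{n+1}$ nearly determines $\zeta_{n+1}$, this defines the required functions $\Gamma_n$ and $A_n$. ∎

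## 5. Proof of Theorems A and B

We use a version of the isomorphism criterion of Anosov and Katok [AK].

**Lemma 6.** *Let $f$ be a measure-preserving automorphism of $(M,\operatorname{vol})$. Let $\eta_n$ on $M$ and $\xi_n$ on $X$ be generating sequences with values in countable sets $\mathcal A_n$. Suppose there are maps $\Lambda_n:\mathcal A_{n+1}\to\mathcal A_n$ and $s_n:\mathcal A_n\to\mathcal A_n$ such that:*

1. *the measures of $\{\eta_n\ne\Lambda_n\eta_{n+1}\}$ and $\{\xi_n\ne\Lambda_n\xi_{n+1}\}$ are summable;*
2. *the total variation distance between the laws of $\eta_n$ and $\xi_n$ tends to zero;*
3. *the measures of $\{\eta_n\circ f\ne s_n\eta_n\}$ and $\{\xi_n\circ T\ne s_n\xi_n\}$ tend to zero.*

*Then $f$ and $T$ are isomorphic.*

*Proof.* By Borel–Cantelli, $\Lambda_n\cdots\Lambda_{k-1}\eta_k$ is almost surely constant for large $k$. Its limit $\tilde\eta_n$ satisfies $\tilde\eta_n=\Lambda_n\tilde\eta_{n+1}$ and $\operatorname{vol}(\tilde\eta_n\ne\eta_n)\to0$. Define $\tilde\xi_n$ in the same way.

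By assumption 2, $\tilde\eta_n$ and $\tilde\xi_n$ have the same law. Both sequences generate, so there is an isomorphism of measure spaces $\Psi:M\to X$ with $\tilde\xi_n\circ\Psi=\tilde\eta_n$ for all $n$.

By assumption 3, the events $\{\tilde\xi_n\Psi f=\tilde\xi_nT\Psi\}$ have measure tending to one. They decrease with $n$, so each has full measure. Hence $\Psi f=T\Psi$. ∎

Take $\xi_n$ and $\Lambda_n$ from Proposition 5. Let $[x]_{n,K}$ be the cell of order $K$ of $x\in\mathcal T_n$, with an arbitrary fixed value outside $\mathcal T_n$. Put $\omega_n=[\,\cdot\,]_{n,k_n'}$. By (S1) and (C1), the laws of $\omega_n$ and $\xi_n$ differ by $O(n^{-2})$.

**Matching consecutive towers.** Put $K_n=k_{n+1}+n^3$. Since $p_{n+1}=p_n^{1+o(1)}$, we have $K_n\le p_n^{\gamma+o(1)}$.

Call $q\in\mathcal D(K_n)$ *good* if the cell $(q,0)$ of $\mathcal T_n$ lies in a single cell $(\bar c,j')$ of order $k_{n+1}$ of $\mathcal T_{n+1}$. By (S4), nearly all cubes are good.

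For good $q$, (S3) gives $j'=ip_n+\Delta$ with $\Delta=O(p_{n-1})$. It also gives $(q,j)\subset(\bar c,j'+j)$ for $0\le j<\ell_n$. Set
$$\Gamma(q)=\Gamma_n(\bar c,i),\qquad\sigma(q)=\Delta-A_n(\bar c,i)=O(p_{n-1}).$$
For the other cubes, choose $\Gamma(q)$ arbitrarily and put $\sigma(q)=0$. For good $q$ and all but $O(p_{n-1})$ values of $j$,
$$\Lambda_n\circ\omega_{n+1}=(\Gamma(q),j+\sigma(q))\quad\text{on }(q,j).\tag{7}$$

By (C3), the law of $\Lambda_n\circ\omega_{n+1}$ is within $O(n^{-2})$ of the law of $\xi_n$. So (7) shows that $\Gamma(q)$ is nearly uniform on $\mathcal D(k_n')$ when $q$ is uniform.

There is therefore a permutation $\pi$ of $\mathcal D(K_n)$ with $\pi(q)\subset\Gamma(q)$ for nearly all $q$. To construct it, fill each cube of $\mathcal D(k_n')$ with its $\Gamma$-preimages as far as there is room, and match the remaining cubes arbitrarily.

Apply Proposition 2 to the dyadic maps $g_n(q,j)=(\pi(q),j+\sigma(q))$. By (7), the resulting diffeomorphisms satisfy
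$$\omega_n\circ h_n=\Lambda_n\circ\omega_{n+1}\quad\text{nearly everywhere}.\tag{8}$$

**Convergence.** Starting from a large index $n_1$, put
$$\Pi_n=h_{n_1}\cdots h_n,\qquad f_n=\Pi_nF\Pi_n^{-1},\qquad e_n=[h_n,F].$$
By (S2), $\Pi_{n-1}$ and $e_n$ have disjoint supports. Identity (6) gives
$$f_n=e_ne_{n-1}\cdots e_{n_1}F.$$
The $e_n$ have disjoint supports, and their $C^r$ distances from the identity are summable for every $r$. Thus $f_n$ and $f_n^{-1}$ converge in $C^\infty$. The limit $f$ is a volume-preserving diffeomorphism. It differs from $f_{n-1}$ on a set of measure $O(2^{-n})$.

Put $\eta_n=\omega_n\circ\Pi_{n-1}^{-1}$. By (8), $\eta_n=\Lambda_n\eta_{n+1}$ nearly everywhere. By (S1), applying $f$ adds one to the level of $\eta_n$ and preserves its cube, nearly everywhere. The three numbered hypotheses of Lemma 6 therefore hold. It remains to show that $(\eta_n)$ generates.

**Generation.** Put $\eta_{n,K}=[\,\cdot\,]_{n,K}\circ\Pi_{n-1}^{-1}$, so that
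$$\eta_{n,K}=[\,\cdot\,]_{n,K}\circ h_n\circ\Pi_n^{-1}.$$
The map $g_n$ permutes the cells of order $\max(K,K_n)$, and $h_n=g_n$ nearly everywhere. By (S4), $\eta_{n,K}$ is therefore nearly determined by $\eta_{n+1,K^+}$, uniformly in $K$, where
$$K^+=\max(K+n^3,\ k_{n+1}').$$

We have $k_{m+1}'\ge k_m'+2m^3$ for every $m$. Iterating this rule, the order at stage $m$ is thus exactly $k_m'$ for all sufficiently large $m$. For such $m$, the function $\eta_m$ determines $\eta_{n,K}$ outside a set of measure
$$O\Big(\sum_{i\ge n}i^{-2}\Big)=O(1/n),$$
with a constant independent of $K$.

For fixed $n$, the functions $\eta_{n,K}$, $K\ge1$, separate the points of $\Pi_{n-1}\mathcal T_n$ modulo a null set. This set has measure $1-O(n^{-2})$. Letting first $m$, then $K$, and then $n$ tend to infinity shows that $(\eta_m)$ generates.

By Lemma 6, $f$ is isomorphic to $T$. This proves Theorem B, with $M=\Sigma\times\mathcal S\times\mathcal S\times\mathbb T$. Moser's theorem identifies $\Sigma$, with its normalized area, with the standard torus. This proves Theorem A. ∎

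## 6. Proof of Theorem C

For odometers there is a direct argument. Like [GK], it uses conjugates of translations in both directions of $\mathbb T^2$. The new translation is always parallel to the strips already constructed.

Write the odometer as $\varprojlim\mathbb Z/q$ along a divisibility chain. We choose a subsequence $(q_n)$ of this chain, which does not change the odometer. Put $R_q(x,y)=(x+1/q,y)$.

Start with $\Pi_1=\mathrm{id}$. Suppose an area-preserving $\Pi_n$ and $q=q_n$ have been chosen, and put
$$f_n=\Pi_nR_q\Pi_n^{-1},\qquad\eta_n=\lfloor qx\rfloor\circ\Pi_n^{-1}\in\mathbb Z/q.$$

The $k$-th inverse power of the baker's map takes horizontal dyadic strips of height $4^{-k}$ to squares of side $2^{-k}$. Approximate it by smoothed quarter-turns as in §3, and rescale the result to each strip $[i/q,(i+1)/q]\times[0,1]$. This gives an area-preserving diffeomorphism $h$ that commutes with $R_q$ and preserves $\lfloor qx\rfloor$. Take $k$ large and the approximation sufficiently accurate. Then, outside measure $2^{-n}$, the pair $(\lfloor qx\rfloor,\lfloor4^ky\rfloor)$ determines $\Pi_nh(x,y)$ to within $2^{-n}$.

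Take a large member $q_{n+1}=aq$ of the chain, and set
$$R'(x,y)=\Big(x+\frac1q,\ y+\frac1{aq}\Big),\qquad f_{n+1}=\Pi_nh\,R'\,(\Pi_nh)^{-1}.$$
As $a\to\infty$, we have $f_{n+1}\to f_n$ in $C^\infty$.

Choose a smooth $\varphi:\mathbb T\to[0,1]$ equal to the fractional part outside measure $2^{-n}$. The area-preserving diffeomorphism
$$\Psi(x,y)=\Big(y-\frac{\varphi(ay-x)}a,\ ay-x\Big)$$
conjugates $R'$ to $R_{aq}$. So we can continue the induction with $\Pi_{n+1}=\Pi_nh\Psi^{-1}$.

The first coordinate $x'$ of $\Psi$ satisfies $ax'\equiv x\pmod1$ outside measure $2^{-n}$. Hence $\eta_{n+1}\equiv\eta_n\pmod{q_n}$ outside that measure. Also, $x'$ is within $1/a$ of $y$. For large $a$, therefore, $\eta_{n+1}$ determines the point to within $2^{-n}$ outside measure $O(2^{-n})$. Thus $(\eta_n)$ generates.

The level sets of $\eta_n$ have null boundaries, and $\eta_n\circ f_n=\eta_n+1$. We can therefore let $q_n$ grow so fast that $f_n$ converges in $C^\infty$ to a diffeomorphism $f$ with
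$$\operatorname{vol}(\eta_n\circ f\ne\eta_n+1)\to0.$$
Each $\eta_n$ is uniform on $\mathbb Z/q_n$. Lemma 6, applied with the coordinate functions of the odometer, finishes the proof. ∎
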